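\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{metathm}[theorem]{Meta-Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\def\ep{\varepsilon}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\av{\operatorname{av}}
\def\dif{\operatorname{dif}}
\def\sech{\operatorname{sech}}
\def\A{{\mathcal A}}\def\B{{\mathcal B}}\def\E{{\mathcal E}}
\def\F{{\mathcal F}}\def\K{{\mathcal K}}\def\Lop{{\mathcal L}}
\def\R{{\mathcal R}}\def\X{{\mathcal X}}\def\Y{{\mathcal Y}}

\begin{document}

\title[Divergence of the expansion of standing waves]
{Divergence of the Stokes expansion of standing gravity waves at almost every depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two-dimensional standing gravity waves on a perfect fluid of finite depth, and their classical expansion in powers of the amplitude. We prove that this expansion has zero radius of convergence for all depths outside a meagre set of Hausdorff dimension zero.

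The proof relies on moving to a complex value of the amplitude, where the small divisors disappear and a fixed point argument gives analytic dependence on the depth. By an argument of Hartogs type, convergence for a large set of depths would then leave a whole interval of depths free of poles of the coefficients. We show that the poles are dense by computing the resonant terms modulo a prime.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The oldest way to compute nonlinear water waves is to expand them in powers of the amplitude $\ep$. For travelling waves this series, due to Stokes, converges \cite{LC,St}. For \emph{standing waves}, which are periodic in both space and time, the series was computed to low orders in \cite{Ra,PP} for infinite depth and in \cite{TK} for finite depth $h$. In infinite depth it exists to all orders \cite{SW,AT}. The question of its convergence has, to our knowledge, remained open.

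The difficulty comes from the divisors $k\tanh kh-j^2\tanh h$. They vanish on a dense set of depths \cite{Co}, and on these grounds divergence has long been expected, here and for the related short-crested waves \cite{Ro,MR}. The paper \cite{AW} gives lower bounds on the divisors for almost every depth, together with computations to very high order. Standing waves do exist for Cantor sets of parameters \cite{PT,IPT,BBHM}, but the Nash--Moser constructions do not decide whether the series converges.

Small divisors alone do not imply divergence. The numerators could vanish along with the divisors. Even when they do not, the series could converge for almost every parameter, as happens in Siegel's linearization theorem \cite{Si}.

Our approach comes from the paper \cite{CCCL} by Calleja, Celletti, Corsi and de la Llave on strongly damped wave equations. We take two ideas from it. The first is to use the perturbative expansion only to low order, and then to apply a contraction argument at nonzero complex values of $\ep$ where the multipliers are bounded from below. The second is that Hartogs' theorem turns analyticity along one-parameter families into joint analyticity, which is obstructed at a resonance. In \cite{CCCL} the obstruction is produced by perturbing the equation. Here the equation is fixed and has no damping. The role of the damping is played by the nonlinear frequency shift, which is not real when $\ep^2$ is imaginary.

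The procedure has three steps.
\begin{enumerate}
\item[a)] Showing that the poles of the coefficients, as functions of the depth, are dense. This consists of
\begin{enumerate}
\item[a1)] reducing the resonant term with prime wave number $p$ modulo $p$;
\item[a2)] identifying the result with a positive integral.
\end{enumerate}
\item[b)] Showing that, at a suitable complex amplitude, the sums of the convergent series are interpolated by an analytic function of the depth.
\item[c)] Extending this function to $\ep=0$, which contradicts a).
\end{enumerate}

Some ingredients have other sources. Potential theory was used to prove divergence in \cite{Il,PM}, for coefficients which are polynomials in the parameter. Ours have dense poles, which is why step b) is needed. The changes of variables in Section~\ref{sec:torus} are complex versions of those of \cite{PT,IPT}. The continuation of the surface equations into the complex plane, where they become local, is in the spirit of \cite{Ta}. The limit system of Section~\ref{sec:sheet} is a relative of the thin sheet model of \cite{Ott}.

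\subsection{Description of the main results}

Informally, we prove the following.

\begin{metathm}
For almost every depth the expansion of the standing wave exists to all orders and diverges for every $\ep\ne0$.
\end{metathm}

The problem is set up in Sections~\ref{sec:model} and \ref{sec:form}, and the results are stated in Section~\ref{sec:results}. Steps a), b), c) occupy Sections~\ref{sec:poles}, \ref{sec:foothold}, \ref{sec:hartogs}. Section~\ref{sec:opt} discusses what remains open.

\section{The model and some preliminary assumptions}\label{sec:model}

\subsection{The equations}

The fluid occupies the region $-h<y<\eta(x,t)$. We choose units so that the periods in $x$ and $t$ are $2\pi$. The gravity $g$ is then an unknown, equal to the inverse square of the dimensionless frequency. The velocity potential $\phi$ is harmonic, $\phi_y=0$ on $y=-h$, and on the surface
\begin{equation}\label{euler}
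\eta_t+\phi_x\eta_x-\phi_y=0,\qquad \phi_t+\tfrac12|\nabla\phi|^2+g\eta=\text{a function of }t .
\end{equation}
Let $\psi=\phi|_{y=\eta}$ and $G(\eta)\psi=(\phi_y-\eta_x\phi_x)|_{y=\eta}$. For $u=(\eta,\psi)$, the equations become $\F(u,g,h)=0$, where
\[
\F(u,g,h)=\Big(\eta_t-G(\eta)\psi,\ \ P_0\Big[\psi_t+g\eta+\frac{\psi_x^2}{2}-\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}\Big]\Big)
\]
and $P_0$ removes the mean in $x$. We always require that $\eta,\psi$ are even in $x$ with zero mean in $x$, that $\eta$ is even in $t$, and that $\psi$ is odd in $t$.

\subsection{Assumptions on the depth}

We use $T=\tanh h\in(0,1)$ as the parameter and set
\[
T_k=\tanh kh,\qquad D_{j,k}=kT_k/T-j^2 .
\]
These are rational functions of $T$. We will use the following conditions.
\begin{itemize}
\item[\bf H1] $D_{j,k}\neq0$ for all integers $k\ge2$ and $j$.
\item[\bf H2] $T$ is irrational and is not a Liouville number.
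\item[\bf H3] $T^4-18T^2+9\ne0$.
\end{itemize}
The set where one of them fails has Hausdorff dimension zero. The set where {\bf H1} fails is countable.

\section{Formulation of the problem}\label{sec:form}

\subsection{Formal power series}

We look for a formal solution
\begin{equation}\label{series}
\eta=\sum_{n\ge1}\ep^n\eta_n,\qquad \psi=\sum_{n\ge1}\ep^n\psi_n,\qquad g=\sum_{n\ge0}\ep^ng_n
\end{equation}
with $\eta_1=\cos x\cos t$, $\psi_1=-T^{-1}\cos x\sin t$ and $g_0=1/T$. We normalize it so that $\ep$ is the coefficient of $\cos x\cos t$ in $\eta$.

At order $n$, the mode with time frequency $j\ge0$ and wave number $k\ge1$ solves a linear system with determinant $D_{j,k}$. The exception is $(j,k)=(1,1)$, where the equations determine $g_{n-1}$ and the coefficient of $\psi_n$. Hence under {\bf H1} the series exists and is unique. By induction, $\eta_n$ and $\psi_n$ contain only modes with $j,k\le n$ and $j\equiv k\equiv n \pmod 2$, and all coefficients are rational functions of $T$.

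We will use the classical frequency correction of Tadjbakhsh and Keller \cite{TK}, which in our units is
\begin{equation}\label{TK}
g=\frac{1+\gamma\ep^2+O(\ep^4)}{T},\qquad \gamma=-\frac{9T^{-4}-12T^{-2}-3-2T^2}{32}.
\end{equation}

\subsection{Choice of spaces}

Fix a depth $h_0$ and let $\rho=h_0/8$. For $f=\sum f_{j,k}e^{i(jt+kx)}$ we set
\[
\|f\|_\Y^2=\sum(1+j^2)(1+k^2)^2e^{2\rho|j|}|f_{j,k}|^2,\qquad
\|f\|_\X^2=\|f\|_\Y^2+\|f_t\|_\Y^2+\|f_x\|_\Y^2 .
\]
We write $\X$ and $\Y$ for the corresponding spaces of pairs with the symmetries of $u$ and of $\F$.

We recall the standard fact that $\eta\mapsto G(\eta)$ extends to a holomorphic map from a complex neighborhood of $0$ in $H^3(\mathbb T)$ to the bounded operators $H^3(\mathbb T)\to H^2(\mathbb T)$; see \cite[Appendix A]{La}. Indeed, flattening the domain with an $H^{7/2}$ extension of $\eta$ gives an elliptic problem whose coefficients depend analytically on $\eta$ in the algebra $H^{5/2}$, and this problem is solved by a Neumann series.

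A change of depth amounts to adding a constant to $\eta$, and the weight $(1+j^2)e^{2\rho|j|}$ defines a Banach algebra of functions of $t$. Therefore $\F$ is holomorphic with values in $\Y$, for small $u\in\X$, complex $g$, and complex $h$ near $h_0$.

\section{Precise statement of the results}\label{sec:results}

Theorem~\ref{thm:poles} is the outcome of step a), Theorem~\ref{thm:foothold} is the outcome of step b), and Theorem~\ref{thm:main} is the final result.

\begin{theorem}\label{thm:poles}
For every odd $j\ge3$ there is a rational number $f_j>0$, whose numerator has $O(j)$ prime factors larger than $j$, with the following property. Let $p$ be a prime with $2j-1\le p<j^2$ which does not divide this numerator. Then the coefficient of $\cos px\cos jt$ in $\eta_p$ has a pole at every zero of $D_{j,p}$ in $(0,1)$.

In particular, the poles of the functions $\eta_n$ are dense in $(0,1)$.
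\end{theorem}

Let $E_M$ be the set of $T$ satisfying {\bf H1} for which
\[
\|\eta_n\|_{L^2}+\|\psi_n\|_{L^2}+|g_n|\le M^n\qquad\text{for all }n\ge1 .
\]
Since $\eta_n$ and $\psi_n$ have degree at most $n$, for $T\in E_M$ and small $\ep$ the series has a sum $u(\ep,T)\in\X$.

\begin{theorem}\label{thm:foothold}
Let $K\subset E_M$ be compact and let $T_0=\tanh h_0\in K$ satisfy {\bf H2} and {\bf H3}. For every sufficiently small $\ep_1\ne0$ with $\ep_1^2\in i\mathbb R$, there exist $\delta>0$ and a bounded holomorphic map
\[
\tilde u:\{|\ep-\ep_1|<\delta\}\times\{|T-T_0|<\delta\}\to\X
\]
which coincides with $u(\ep,T)$ whenever $T\in K$.
\end{theorem}

\begin{theorem}\label{thm:main}
There is a meagre set of depths, of Hausdorff dimension zero, outside which the series \eqref{series} is defined to all orders and
\[
\limsup_{n\to\infty}\|\eta_n\|_{L^2}^{1/n}=\infty .
\]
\end{theorem}

\begin{remark}
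Any two Sobolev norms of $\eta_n$ differ at most by a power of $n$. So for these depths $\sum\ep^n\eta_n$ diverges even as a series of distributions, for every $\ep\ne0$.

Another choice of amplitude does not help. If the series converged in a parameter $\ep'=\ep+O(\ep^2)$, then $\ep$, being a Fourier coefficient of $\eta$, would be an invertible analytic function of $\ep'$. For the same reason, at these depths no analytic curve of standing waves leaves the state of rest in the direction $\cos x\cos t$.
\end{remark}

\section{Existence of poles: proof of Theorem~\ref{thm:poles}}\label{sec:poles}

Throughout this section, $j\ge3$ is odd, $p\ge2j-1$ is prime, and $c=1/T$. We write $l$ for a general time frequency.

\subsection{The highest harmonics}

Keep in \eqref{series} only the terms proportional to $\ep^ne^{inx}$. This operation respects products and Fourier multipliers. With $Z=\ep e^{ix}/4$, it gives series
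\[
\eta=\sum\eta_{l,k}Z^ke^{ilt},\qquad
\phi=i\sum a_{l,k}Z^ke^{ilt}(\cosh ky+T_k\sinh ky),
\]
summed over $k\ge1$, $|l|\le k$, $l\equiv k\pmod2$. They solve \eqref{euler} with $g=c$ and zero right hand sides. We have $\eta_{\pm1,1}=1$ and $a_{\pm1,1}=\pm c$. For $k\ge2$,
\begin{equation}\label{rec}
l\eta_{l,k}-kT_ka_{l,k}=R_{l,k},\qquad c\eta_{l,k}-la_{l,k}=S_{l,k}.
\end{equation}
Here $R_{l,k}$ and $S_{l,k}$ are polynomials in the $\eta_{l',k'}$, $a_{l',k'}$, $T_{k'}$ with $k'<k$. Their coefficients are rational, and their denominators contain only the prime $2$ and primes less than $k$. In particular,
\begin{equation}\label{F}
D_{j,p}\,a_{j,p}=F,\qquad\text{where } F=jS_{j,p}-cR_{j,p}.
\end{equation}

\subsection{Reduction modulo $p$}

Let $\R$ be the ring of functions $c^NP(c)/Q(c)$ with $N\in\mathbb Z$, $P,Q\in\mathbb Z[c]$ and $p\nmid Q(0)$. An element of $\R$ is a unit exactly when its leading Laurent coefficient at $c=0$ is a $p$-adic unit.

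\begin{lemma}\label{lem:unit}
If the leading Laurent coefficient of $a_{j,p}$ at $c=0$ is a $p$-adic unit, then $\eta_{j,p}$ has a pole at every zero of $D_{j,p}$ in $0<T<1$.
\end{lemma}

\begin{proof}
We have $T_k=N_k/M_k$, where $2N_k=(c+1)^k-(c-1)^k$ and $2M_k=(c+1)^k+(c-1)^k$. Hence $T_k\in\R$ for $k<p$, and
\[
D_{l,k}=\begin{cases}1-l^2+\frac13(k^2-1)c^2+O(c^4),&k\text{ odd},\\ -l^2+k^2c^2+O(c^4),&k\text{ even}.\end{cases}
\]
For $2\le k<p$, $|l|\le k$ and $l\equiv k\pmod 2$, the leading coefficient is prime to $p$, so $D_{l,k}$ is a unit of $\R$. By induction, all $\eta_{l,k}$ and $a_{l,k}$ with $k<p$ belong to $\R$, and so do $S_{j,p}$ and $F$. By \eqref{F} and the hypothesis, $F$ is a unit.

The zeros of $D_{j,p}$ are roots of
\[
pN_p-j^2M_p/c=(p^2-j^2)c^{p-1}+\dots+p(1-j^2).
\]
The omitted coefficients are divisible by $p$, so this polynomial is irreducible by Eisenstein's criterion. By Gauss' lemma, it divides no integer polynomial whose constant term is prime to $p$. Therefore, at its roots, elements of $\R$ are finite and units are nonzero. By \eqref{F}, $a_{j,p}$ has a pole there. By the second equation of \eqref{rec}, so does $\eta_{j,p}$.
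\end{proof}

\subsection{The limit $c\to0$}\label{sec:sheet}

We now compute the leading coefficient of $a_{j,p}$. All computations in this subsection are formal.

Put $c=\tanh\mu$, $\nu=\mu^2$, $Z=\nu X$ and $Y=y+\mu$. Then $T_k=\coth k\mu$ for odd $k$ and $T_k=\tanh k\mu$ for even $k$. So the potential takes the form
\[
\Phi(x,Y,t)=\sum_{k\text{ even}}\chi_k(t)X^k\cosh kY+\sum_{k\text{ odd}}\varphi_k(t)X^k\frac{\sinh kY}{k}.
\]
We set $\chi=\sum\chi_kX^k$ and $\varphi=\sum\varphi_kX^k$. A subscript $l,k$ on a series in $X$ denotes its coefficient of $X^ke^{ilt}$. Thus
\begin{equation}\label{aphi}
a_{j,p}=-i\varphi_{j,p}\,\nu^{-p}\,\frac{\sinh p\mu}{p}.
\end{equation}

Write $\eta=V+\mu b$, with $V$ odd and $b$ even in $X$. The surface is $Y=V+\mu(1+b)$. The symmetry $(x,Y)\mapsto(x+\pi,-Y)$ preserves $\Phi$ and maps the surface to $Y=V-\mu(1+b)$. If $f^\pm$ are the values of a function on these two surfaces, we write
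\[
\av f=\frac{f^++f^-}{2},\qquad \dif f=\frac{f^+-f^-}{2\mu}.
\]
Let $Q=\int_0^Y\Phi_x\,dY$ and $\B=\Phi_t+\frac12|\nabla\Phi|^2$. The odd and even parts of \eqref{euler} are
\begin{equation}\label{four}
\begin{aligned}
V_t+\partial_x\av Q&=\varphi,&\qquad b_t+\partial_x\dif Q&=0,\\
\av\B+c\mu\, b&=0,&\qquad \dif\B+(c/\mu)V&=0 .
\end{aligned}
\end{equation}
The coefficients of these equations are power series in $\nu$.

\begin{lemma}\label{lem:orders}
The $l$-th time harmonics of $V,b,\varphi,\chi$ are $O(\nu^{\max(1,|l|)})$. Moreover $V=2\nu A\cos t+O(\nu^2)$, where
\[
A=\frac{X}{1-\frac38X^2}.
\]
\end{lemma}

\begin{proof}
We use induction on the power $k$ of $X$. For $k=1$ we have $V=2\nu X\cos t$, and the bounds hold. For $k\ge2$, the nonlinear terms of \eqref{four} in harmonic $l$ are $O(\nu^{\max(2,|l|)})$. The determinant of the linear part equals $D_{l,k}$ times a unit of $\mathbb Q[[\nu]]$. It has order $0$ in $\nu$ if $|l|\ge2$ and order $1$ if $|l|\le1$. This proves the first claim.

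By parity in $t$, it follows that $V=2\nu A\cos t+O(\nu^2)$, $b=\nu b_0+O(\nu^2)$ and $\chi=O(\nu^2)$, with $A$ and $b_0$ independent of $t$. Insert
\[
\Phi=\chi+Y\varphi-\tfrac12Y^2\chi_{xx}-\tfrac16Y^3\varphi_{xx}+\cdots
\]
in \eqref{four}. Modulo $\nu^3$, the first, third and fourth equations read
\begin{gather*}
V_t+\tfrac\nu2\varphi_{xx}=\varphi,\qquad \chi_t+V\varphi_t+\tfrac12\varphi^2+\nu b=0,\\
(1+b)\varphi_t-\tfrac\nu6\varphi_{txx}+(1-\tfrac\nu3)V=0 .
\end{gather*}
The time average of the second of these gives $b_0=A^2$. The first harmonic of the last one then gives $A_{xx}+A+3A^3=0$. With $\theta=X\partial_X$ we have $\partial_x^2=-\theta^2$, so $\theta^2A=A+3A^3$. The unique solution of the form $X+O(X^2)$ is the stated one.
\end{proof}

We will use the identity
\begin{equation}\label{theta}
\theta^2A^n=n^2A^n+\tfrac32n(n+1)A^{n+2}.
\end{equation}

By Lemma~\ref{lem:orders}, we may replace $e^{it}$ by $e^{it}/\nu$ and let $\nu\to0$. This respects products and derivatives. For the rest of this section, the letters $V,b,\varphi,\chi,\Phi,Q,\B$ denote the limits. They contain only positive time frequencies, and $V=Ae^{it}+\cdots$. By \eqref{aphi},
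\begin{equation}\label{lead}
a_{j,p}=c^{2j-2p+1}\big(-i\varphi_{j,p}+O(c)\big).
\end{equation}
With $\Phi,Q,\B$ and their derivatives evaluated at $Y=V$, the system \eqref{four} becomes
\begin{equation}\label{limit}
\begin{aligned}
V_t+\partial_x[Q(x,V)]&=\varphi,&\qquad b_t+\partial_x[(1+b)\Phi_x]&=0,\\
\B&=0,&\qquad (1+b)\B_Y+V&=0 .
\end{aligned}
\end{equation}
The first equation is equivalent to $V_t+\Phi_xV_x=\Phi_Y$.

We pass to Lagrangian coordinates. Let $x=s+\xi(s,t)$ solve $x_t=\Phi_x$, where $\xi$ has only positive time frequencies, and let $y=V(x,t)$. The first two equations of \eqref{limit} give $y_t=\Phi_Y$ and $(1+b)x_s=1$. Hence $x_{tt}=\B_x$ and $y_{tt}=\B_Y$. The third equation gives $\B_x=-\B_YV_x$. With the fourth, we obtain
\begin{equation}\label{sheet}
y_{tt}=-y\,x_s,\qquad x_{tt}=y\,y_s .
\end{equation}
Write $y=\sum_{l\text{ odd}}y_le^{ilt}$ and $\xi_s=q=\sum_{l\text{ even}}q_le^{ilt}$. Then
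\begin{equation}\label{yrec}
y_1=A,\qquad q_l=\frac{\theta^2(y^2)_l}{2l^2},\qquad y_l=\frac{(yq)_l}{l^2-1}\quad(l\ge3).
\end{equation}
By \eqref{theta}, $y_j$ is an odd polynomial in $A$ of degree at most $2j-1$, with rational coefficients.

\subsection{Non-vanishing of the resonant term}

Define a linear form on odd polynomials in $A$, and a number, by
\[
I(A^{2n+1})=(-6)^{-n}\binom{2n}{n},\qquad f_j=I(y_j).
\]

\begin{lemma}\label{lem:cong}
Let $p=2r+1$. Then $-i\varphi_{j,p}\equiv j^3(3/8)^rf_j\pmod p$.
\end{lemma}

\begin{proof}
In \eqref{limit} and \eqref{sheet}, the harmonics $l\le j$ are obtained from $A$ by differentiation, multiplication, and division by integers not exceeding $j+1<p$. So all their coefficients are $p$-integral. Consequently, the coefficient of $X^pe^{ijt}$ in any space derivative of such terms vanishes modulo $p$.

We apply this to the first equation of \eqref{limit} and to the Taylor formula
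\[
y\,x_s=V(s,t)+\partial_s\sum_{n\ge1}\frac{\xi^n}{n!}\,\partial_s^{n-1}V(s,t),
\]
in which only the terms with $n<j$ contribute. Together with \eqref{sheet}, this gives
\[
-i\varphi_{j,p}\equiv jV_{j,p}\equiv j(y\,x_s)_{j,p}=j^3y_{j,p}.
\]
The coefficient of $X^p$ in $A^{2n+1}$ is $(3/8)^{r-n}\binom{r+n}{2n}$. Here $2n\le2j-2<p$ and $r\equiv-1/2$, so
\[
\binom{r+n}{2n}\equiv\binom{n-1/2}{2n}=(-16)^{-n}\binom{2n}{n}.
\]
Hence $y_{j,p}\equiv(3/8)^rI(y_j)$.
\end{proof}

\begin{lemma}\label{lem:pos}
We have $f_j>0$ for every odd $j$.
\end{lemma}

\begin{proof}
The identity \eqref{theta} also holds for $A=i\sqrt{2/3}\,\sech\sigma$ and $\theta=d/d\sigma$, with $\sigma\in\mathbb R$. Since $\int\sech^{2n+1}=\pi4^{-n}\binom{2n}{n}$, we get $f_j=\int y_j\,d\sigma\big/\int A\,d\sigma$.

Put $y_l=iv_l$. Then
\[
q_l=-\frac{(v^2)_l''}{2l^2},\qquad v_l=\frac{(vq)_l}{l^2-1}.
\]
The Fourier transform of $\sech$ is positive, products become convolutions, and $-d^2/d\sigma^2$ has a symbol which is positive away from $0$. By induction, $\hat q_l>0$ away from $0$ and $\hat v_l>0$ everywhere. So $f_j=\hat v_j(0)/\hat v_1(0)>0$.
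\end{proof}

The numerator of $f_j$ is at most $e^{Cj\log j}$ by Lemma~\ref{lem:height} in the Appendix, so it has $O(j)$ prime factors larger than $j$. The first part of Theorem~\ref{thm:poles} now follows from \eqref{lead} and Lemmas~\ref{lem:unit}, \ref{lem:cong} and \ref{lem:pos}.

For the density, let $0<T'<T''<1$. By the prime number theorem, the number of primes in $(T'j^2,T''j^2)$ is of order $j^2/\log j$. So for large odd $j$ one of them, $p$, does not divide the numerator of $f_j$. Since $T_p\to1$ locally uniformly, $D_{j,p}$ changes sign at a point $p/j^2+o(1)$. This completes the proof of Theorem~\ref{thm:poles}.

\begin{remark}
One finds $y_3=(4A^3+9A^5)/64$ and $f_3=1/384$. This gives poles of $\eta_5$ and $\eta_7$ at $h\approx0.62$ and $h\approx1.04$.
\end{remark}

\section{Analyticity in the depth: proof of Theorem~\ref{thm:foothold}}\label{sec:foothold}

The equation $\F=0$ is easy to solve for the modes with $|j|>2|k|$. For the remaining high modes we replace it by an equation which holds in the complex domain and is elliptic on a suitable torus.

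Constants in this section may depend on $M$ and $T_0$, but not on $\ep$. We write $\langle\cdot\rangle$ for the average in $(s,t)$. For holomorphic functions it can be computed on any torus homotopic to the real one.

\subsection{A local equation in the complex domain}

There is $\ep_0>0$ with the following property. For $T\in K$ and $|\ep|\le\ep_0$, the sum $u(\ep,T)$ is holomorphic and $O(\ep)$ on $|\Im x|,|\Im t|\le3h_0$, solves $\F=0$, and depends continuously on $T\in K$. From now on $T$ is close to $T_0$.

Given $(u,h)$, define
\begin{equation}\label{W}
W(z,t)=\frac{1}{i\pi}\sum_{k\ge1}\sin k(z+ih)\int_0^{2\pi}\big(\psi_x-iG(\eta)\psi\big)e^{ikx-k(\eta+h)}\,dx .
\end{equation}
This function is odd in $t$ and of size $O(\|u\|_\X)$. For small $u\in\X$ and complex $h$ near $h_0$, it depends holomorphically on $(u,h)$, as a bounded holomorphic function on $|\Im z+h_0|<h_0/2$, $|\Im t|<\rho$.

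For real data, $W$ is the complex velocity $\phi_x-i\phi_y$, reflected across the bottom. Indeed, that velocity is odd in $z+ih$, and its Fourier coefficients can be computed on the surface, where $(\phi_x-i\phi_y)\,dz=(\psi_x-iG(\eta)\psi)\,dx$.

Now let $u=u(\ep,T)$ with $T\in K$. The particles on the surface move according to
\[
x_t=\frac{\psi_x-\eta_x\eta_t}{1+\eta_x^2},\qquad y=\eta(x,t).
\]
The vector field is odd and periodic in $t$, so the trajectories are even and periodic. Put $z=x+iy$ and $w=x-iy$, and label each particle by the time average $s$ of $w$. Then $z-s$ and $w-s$ are periodic, holomorphic and $O(\ep)$ for $|\Im s|,|\Im t|\le2h_0$.

For $|\Im s+h_0|\le h_0/4$ and $|\Im t|<\rho$ we have
\begin{gather}
w=s+\partial_t^{-1}W(z,t),\label{w}\\
(z_{tt}+ig)w_s+(w_{tt}-ig)z_s=0,\qquad \langle y\,x_s\rangle=0,\label{local}
\end{gather}
where $\partial_t^{-1}$ is the primitive with zero time average. For real waves, these equations say that the particles move with the fluid, that the pressure is constant along the surface, and that the mean level is zero. They extend by analytic continuation, first in $s$ and then in $t$ and $\ep$.

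A change of variables also gives the Fourier coefficients of $u$:
\begin{equation}\label{coef}
\eta_{j,k}=\langle y\,x_s\,e^{-ikx-ijt}\rangle,\qquad
ik\,\psi_{j,k}=\langle(x_tx_s+y_ty_s)e^{-ikx-ijt}\rangle .
\end{equation}

\subsection{Choice of a complex torus}\label{sec:torus}

Let $z^0,w^0,W^0,g^0$ correspond to $u(\ep,T_0)$. In this subsection and the next we write $T$ for $T_0$. Set
\[
m=\frac{w^0_s}{g^0+iw^0_{tt}}=T\big(1+\ep m_1+\ep^2m_2+O(\ep^3)\big).
\]
The term of order $\ep$ in $w^0$ is $w_1=-(T^{-1}\sin s+i\cos s)\cos t$. The term of order $\ep^2$ enters $m_2$ only through derivatives, which have zero average. Therefore
\[
m_1=(T-T^{-1})\cos s\cos t,\qquad
\langle m_2\rangle=-\gamma-iT\langle m_1\,\partial_t^2w_1\rangle=-\gamma+\frac{T^2-1}{4}.
\]

Let $\lambda(s)$ be the time average of $m^{-1/2}$, and let $\beta=\langle\lambda^{-2}\rangle$. Define new variables by
\[
\tau=\frac{1}{\lambda(s)}\int_0^tm^{-1/2}\,dt,\qquad \sigma'(s)=\frac{1}{\beta\lambda(s)^2},
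\]
with $\sigma-s$ of zero average. This change of variables is $O(\ep)$-close to the identity and preserves the periods and the parity in time. It gives
\begin{equation}\label{flat}
\frac{1}{\sigma'}\big(m\partial_t^2-i\partial_s\big)=\beta\partial_\tau^2-i\partial_\sigma+O(\ep)\partial_\tau .
\end{equation}
Using \eqref{TK}, we find
\begin{equation}\label{beta}
\frac{\beta}{T}=1+\ep^2\big\langle m_2-\tfrac34m_1^2\big\rangle+O(\ep^3)
=1+\frac{T^4-18T^2+9}{32T^4}\,\ep^2+O(\ep^3).
\end{equation}
From now on $\ep=\ep_1$ is small and $\ep^2$ is imaginary. By {\bf H3}, $|\Im\beta|\ge|\ep|^2/C$.

We work on the torus $\Gamma=\{\Im\sigma=-h_0,\ \Im\tau=0\}$. On functions defined only on $\Gamma$, we interpret $\partial_t$ as $\tau_t\partial_\tau$ and $\partial_s$ as $\sigma'\partial_\sigma+\tau_s\partial_\tau$. Accordingly, for $f$ odd in $\tau$, $\partial_t^{-1}f$ is $\partial_\tau^{-1}(t_\tau f)$ minus its average with respect to $t_\tau\,d\tau$.

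We expand functions on $\Gamma$ in $e^{ij\tau+ik\Re\sigma}$ and use the weights
\[
\Omega=1+|k|+j^2,\qquad \omega=\frac{\Omega}{1+|j|}.
\]
Let $\A_1,\A_\omega,\A_\Omega$ be the spaces of functions, even in $\tau$, whose Fourier coefficients are summable with the weights $1,\omega,\Omega$. The spaces $\A_1$ and $\A_\Omega$ are algebras, and multiplication by a smooth function is bounded in all three norms. The operator $\partial_t^{-1}$ is bounded from the norm $\|\cdot\|_\omega$ to the norm $\|\cdot\|_\Omega$.

For $z\in s+\A_\Omega$ close to $z^0$, define $w$ by \eqref{w}, put $x=(z+w)/2$ and $y=(z-w)/2i$, and set
\[
\E(z;W,g)=\frac{(z_{tt}+ig)w_s+(w_{tt}-ig)z_s}{\sigma'\,(g^0+iw^0_{tt})}+2i\langle y\,x_s\rangle .
\]
By the algebra properties, $\E$ is holomorphic in $(z,W,g)$ with values in $\A_1$. By \eqref{local}, it vanishes on all the solutions $u(\ep',T')$ with $T'\in K$ and $(\ep',T')$ close to $(\ep_1,T_0)$.

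\subsection{Bounds on the linearized operator}

Let $\Lop=\partial_z\E(z^0;W^0,g^0)$.

\begin{lemma}\label{lem:inverse}
The operator $\Lop:\A_\Omega\to\A_1$ is invertible and $\|\Lop^{-1}\|\le C|\ep|^{-3}$. Moreover, there is an integer $r$, independent of $\ep$, such that
\[
\|\Lop^{-1}f\|_\Omega\le C\|f\|_{C^r(\Gamma)} .
\]
\end{lemma}

\begin{proof}
A variation $v$ of $z$ produces the variation $\partial_t^{-1}(W^0_zv)$ of $w$, whose norm in $\A_\Omega$ is at most $C|\ep|\,\|v\|_\omega$. Hence, by \eqref{flat},
\[
\Lop=\Delta+\ep P_1+\ep^2P_2 .
\]
Here $\Delta$ is the multiplier $k-\beta j^2$, except that it equals $1$ on constants. The operators $P_1,P_2:\A_\omega\to\A_1$ are bounded uniformly in $\ep$.

Every coefficient of $\Lop$ is constant at order $\ep^0$ and is a combination of $e^{\pm i\sigma\pm i\tau}$ at order $\ep$. So $P_1$ couples $(j,k)$ only to the four modes $(j\pm1,k\pm1)$.

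By \eqref{beta}, $|\Delta|\ge|\ep|^2\Omega/C$ for all modes. For a large constant $J$, let
\[
N=\{(j,k):\ |j|\ge J,\ |k-j^2\Re\beta|\le T|j|/2\},
\]
and let $N'$ be the set of modes $(j\pm1,k\pm1)$ with $(j,k)\in N$. Changing $j$ by one changes $j^2\Re\beta$ by about $2T|j|$. Therefore $|\Delta|\ge\omega/C$ on $N'$, with $C$ independent of $J$. Outside $N$ we have $|\Delta|\ge\omega/C_J$ for small $\ep$. For $|j|<J$ this uses that $T$ is irrational.

Let $\Lop v=f$, and denote by subscripts the restrictions to sets of modes. Then
\begin{align*}
\|v_{N'}\|_\omega&\le C\big(|\ep|\,\|v\|_\omega+\|f\|_1\big),\\
\|v_{N^c}\|_\omega&\le C_J\big(|\ep|\,\|v\|_\omega+\|f\|_1\big),\\
|\ep|^2\|v_N\|_\Omega&\le C\big(|\ep|\,\|v_{N'}\|_\omega+|\ep|^2\|v\|_\omega+\|f\|_1\big).
\end{align*}
Since $\|v_N\|_\omega\le\|v_N\|_\Omega/J$, the first and third inequalities give
\[
\|v_N\|_\omega\le\frac CJ\big(\|v\|_\omega+|\ep|^{-2}\|f\|_1\big).
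\]
We fix $J$ large and then take $\ep$ small. This yields $\|v\|_\omega\le C|\ep|^{-2}\|f\|_1$. The equation then gives $\|\Delta v\|_1\le C|\ep|^{-1}\|f\|_1$, and so $\|v\|_\Omega\le C|\ep|^{-3}\|f\|_1$. The same estimate holds along the segment from $\Delta$ to $\Lop$. Hence $\Lop$ is invertible by the method of continuity.

For the last claim we use an approximate solution. Write $\Lop=\Delta_0+\ep S$, where $\Delta_0$ is $\Delta$ with $\beta$ replaced by $T$. The operator $S$ loses a fixed number of derivatives, uniformly in $\ep$. By {\bf H2}, so does $\Delta_0^{-1}$. The function
\[
v_*=\Delta_0^{-1}\sum_{n=0}^2(-\ep S\Delta_0^{-1})^nf
\]
therefore satisfies $\|v_*\|_\Omega\le C\|f\|_{C^r}$ and $\|\Lop v_*-f\|_1\le C|\ep|^3\|f\|_{C^r}$. The bound on $\Lop^{-1}$ finishes the proof.
\end{proof}

By the implicit function theorem, the equation $\E=0$ has a locally unique solution $z$, which is holomorphic in $(W,g)$ near $(W^0,g^0)$.

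Given $(u,g,h)$, we compute $W$ by \eqref{W}, then $z$ and $w$, and then the right hand sides of \eqref{coef} as integrals over $\Gamma$. We do this for $k>k_0$ and $|j|\le2k$, where $k_0$ will be chosen below, and we extend evenly in $k$. Let $\K(u,g,h)$ be the pair with the resulting Fourier coefficients, and let $\Pi$ be the projection on these modes.

On $\Gamma$, for these modes, $|e^{-ikx-ijt}|\le e^{-3h_0k/4}$, whereas $e^{\rho|j|}\le e^{h_0k/4}$. So $\K$ is holomorphic with values in $\X$.

At the base point, variations $(\dot u,\dot g)$ produce the variation $\dot z=-\Lop^{-1}f$, where $f=\partial_W\E\,\dot W+\partial_g\E\,\dot g$. Since $w^0_s-z^0_s=O(\ep)$, Cauchy's estimates give $\|f\|_{C^r}\le C(\|\dot u\|_\X+|\ep\dot g|)$. By Lemma~\ref{lem:inverse}, $\dot z$ and $\dot w$ obey the same bound in $\A_\Omega$. Consequently
\begin{equation}\label{DK}
\|D\K\,(\dot u,\dot g)\|_\X\le Ce^{-h_0k_0/4}\big(\|\dot u\|_\X+|\ep_1\dot g|\big),
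\end{equation}
with $C$ independent of $\ep_1$ and $k_0$.

\subsection{Existence of the fixed point}

We now let $(\ep,h)$ vary in a complex neighborhood of $(\ep_1,h_0)$, keeping $\Gamma$ fixed. Consider the system
\begin{equation}\label{system}
(1-\Pi)\F(u,g,h)=0,\qquad \Pi u=\K(u,g,h),
\end{equation}
in which the coefficient of $\cos x\cos t$ in $\eta$ is prescribed to be $\ep$. The unknowns are the remaining coefficients of $u$ and the number $\kappa=\ep_1g$. For $T\in K$ the sums of \eqref{series} solve \eqref{system}. This follows from \eqref{coef}, their continuity in $(\ep,T)$, and the local uniqueness of $z$.

At the base point, the derivative of $\F$ in these unknowns is $L_0+O(\ep_1)$, where
\[
L_0(\dot u,\dot\kappa)=\big(\dot\eta_t-G(0)\dot\psi,\ \ \dot\psi_t+\dot\eta/T_0+\dot\kappa\cos x\cos t\big).
\]
Each block of $L_0$ is invertible, by {\bf H1} and, for the mode $(1,1)$, because of the unknown $\dot\kappa$. In the range of $1-\Pi$, all but finitely many modes have $|j|>2|k|$, and there the inverse blocks are $O(1/|j|)$. So on this range $L_0^{-1}$ is bounded from $\Y$ to $\X\times\mathbb C$, by a constant $C_{k_0}$.

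The solutions of \eqref{system} are the fixed points of
\[
(u,\kappa)\mapsto(u,\kappa)-L_0^{-1}(1-\Pi)\F-(\Pi u-\K,0).
\]
By \eqref{DK}, the derivative of this map at the base point has norm at most $Ce^{-h_0k_0/4}+C_{k_0}|\ep_1|$. We choose first $k_0$ large and then $\ep_1$ small, so that this is less than $1/2$.

The map is then a contraction of a small ball, uniformly for $(\ep,h)$ close to $(\ep_1,h_0)$. Its fixed point is holomorphic in the parameters. By uniqueness, its first component $\tilde u$ equals $u(\ep,T)$ for $T\in K$. This proves Theorem~\ref{thm:foothold}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:hartogs}

Suppose that {\bf H1} holds and that the series for $\eta$ has a positive radius of convergence. For small $\eta$, the operator $G(\eta)$ is invertible on functions of zero mean. So $\psi=G(\eta)^{-1}\eta_t$ is analytic in $\ep$, and the mode $(1,1)$ of $\F=0$ shows that $g$ is analytic too. Hence $T\in E_M$ for some integer $M$.

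By Theorem~\ref{thm:poles}, each $E_M$ is nowhere dense. It remains to prove that it has Hausdorff dimension zero.

Assume that this fails. The Borel set of points of $E_M$ satisfying {\bf H2} and {\bf H3} then has positive dimension. By Frostman's lemma, it contains a compact set $K$ of positive logarithmic capacity. By Kellogg's theorem, the points of $K$ at which $K$ is thin form a set of zero capacity. So we may choose $T_0\in K$ at which $K$ is not thin. We refer to \cite{Ran} for the potential theory used here.

The functions $u(\cdot,T)$, $T\in K$, are holomorphic and uniformly bounded on a disc $|\ep|\le\ep_0$. Apply Theorem~\ref{thm:foothold} with $|\ep_1|\le\ep_0/4$ and expand
\[
\tilde u(\ep,T)=\sum_{n\ge0}b_n(T)(\ep-\ep_1)^n .
\]
The functions $b_n$ are holomorphic on the disc $U=\{|T-T_0|<\delta\}$. Let $K'=K\cap\{|T-T_0|\le\delta/2\}$. Cauchy's estimates give
\[
\|b_n\|_\X\le C\delta^{-n}\ \text{ on }U,\qquad \|b_n\|_\X\le C(3|\ep_1|)^{-n}\ \text{ on }K' .
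\]

Let $\vartheta(T)$ be the harmonic measure of $\partial U$ in $U\setminus K'$. Since $\log\|b_n\|_\X$ is subharmonic, the two-constants theorem gives
\[
\|b_n(T)\|_\X\le C\big(\delta^{\vartheta(T)}(3|\ep_1|)^{1-\vartheta(T)}\big)^{-n}.
\]
As $K'$ is not thin at $T_0$, we have $\vartheta(T)\to0$ when $T\to T_0$. So $\|b_n\|_\X\le C(2|\ep_1|)^{-n}$ on a complex disc $U'$ centered at $T_0$.

Thus $\tilde u$ extends holomorphically to $\{|\ep|<|\ep_1|\}\times U'$. Its Taylor coefficients at $\ep=0$ are holomorphic on $U'$. They agree with the rational functions $(\eta_n,\psi_n)$ on $K'\cap U'$, a set which accumulates at $T_0$. Therefore no $\eta_n$ has a pole in $U'$. This contradicts Theorem~\ref{thm:poles}, and the proof is complete.

\section{Optimality of the results}\label{sec:opt}

Theorem~\ref{thm:main} does not exhibit a particular depth at which the series diverges, because step c) needs a set of positive capacity. Nor does it cover infinite depth, where there is no parameter to vary. We know of no depth at which the series converges, and we expect that the exceptional set is an artifact of the method.

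\begin{conjecture}
The series \eqref{series} diverges at every finite depth satisfying {\bf H1}.
\end{conjecture}

\appendix
\section{The size of $f_j$}

The count below is of the kind introduced by Siegel \cite{Si}.

\begin{lemma}\label{lem:height}
The numerator of $f_j$ is at most $e^{Cj\log j}$.
\end{lemma}

\begin{proof}
Iterating \eqref{yrec}, we write $y_j$ as a sum over at most $4^j$ planar binary trees with $j$ leaves. By \eqref{theta}, each tree contributes a polynomial in $A$ with integer coefficients of size at most $j^{Cj}$, divided by a product over the internal vertices. A vertex with $l$ leaves below it contributes the factor $2l^2$ or $(l-1)(l+1)$. Hence $f_j\le j^{Cj}$, and it suffices to bound a common denominator.

Fix a prime power $Q\le j+1$ and $e\in\{0,\pm1\}$. Mark the internal vertices with $l\equiv e\pmod Q$. Assign each leaf to its nearest marked ancestor, if it has one. A marked vertex with at most one maximal marked descendant receives at least $Q-1$ leaves. The other marked vertices are fewer than the minimal marked ones. So there are at most $2j/(Q-1)$ marked vertices.

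It follows that the least common denominator of all the trees has logarithm at most
\[
Cj\sum_{Q\le j+1}\frac{\Lambda(Q)}{Q}=O(j\log j),
\]
where $\Lambda$ is von Mangoldt's function. The form $I$ contributes a further denominator dividing $6^j$.
\end{proof}

\begin{thebibliography}{BBHM18}

\bibitem[AW24]{AW} A. Abassi and J. Wilkening, \emph{The semi-analytic theory and computation of finite-depth standing water waves}, arXiv:2401.00844.

\bibitem[AT87]{AT} C. J. Amick and J. F. Toland, \emph{The semi-analytic theory of standing waves}, Proc. Roy. Soc. London A 411 (1987).

\bibitem[BBHM18]{BBHM} P. Baldi, M. Berti, E. Haus and R. Montalto, \emph{Time quasi-periodic gravity water waves in finite depth}, Invent. Math. 214 (2018).

\bibitem[CCCL17]{CCCL} R. Calleja, A. Celletti, L. Corsi and R. de la Llave, \emph{Response solutions for quasi-periodically forced, dissipative wave equations}, SIAM J. Math. Anal. 49 (2017).

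\bibitem[Con64]{Co} P. Concus, \emph{Standing capillary-gravity waves of finite amplitude: Corrigendum}, J. Fluid Mech. 19 (1964).

\bibitem[Ily79]{Il} Yu. S. Ilyashenko, \emph{Divergence of series reducing an analytic differential equation to linear normal form at a singular point}, Funct. Anal. Appl. 13 (1979).

\bibitem[IPT05]{IPT} G. Iooss, P. I. Plotnikov and J. F. Toland, \emph{Standing waves on an infinitely deep perfect fluid under gravity}, Arch. Ration. Mech. Anal. 177 (2005).

\bibitem[Lan13]{La} D. Lannes, \emph{The Water Waves Problem}, Amer. Math. Soc., 2013.

\bibitem[LC25]{LC} T. Levi-Civita, \emph{D\'etermination rigoureuse des ondes permanentes d'ampleur finie}, Math. Ann. 93 (1925).

\bibitem[MR87]{MR} T. R. Marchant and A. J. Roberts, \emph{Properties of short-crested waves in water of finite depth}, J. Austral. Math. Soc. Ser. B 29 (1987).

\bibitem[Ott72]{Ott} E. Ott, \emph{Nonlinear evolution of the Rayleigh--Taylor instability of a thin layer}, Phys. Rev. Lett. 29 (1972).

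\bibitem[PP52]{PP} W. G. Penney and A. T. Price, \emph{Finite periodic stationary gravity waves in a perfect liquid}, Phil. Trans. Roy. Soc. London A 244 (1952).

\bibitem[PM03]{PM} R. P\'erez-Marco, \emph{Convergence or generic divergence of the Birkhoff normal form}, Ann. of Math. 157 (2003).

\bibitem[PT01]{PT} P. I. Plotnikov and J. F. Toland, \emph{Nash--Moser theory for standing water waves}, Arch. Ration. Mech. Anal. 159 (2001).

\bibitem[Ran95]{Ran} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge Univ. Press, 1995.

\bibitem[Ray15]{Ra} Lord Rayleigh, \emph{Deep water waves, progressive or stationary, to the third order of approximation}, Proc. Roy. Soc. London A 91 (1915).

\bibitem[Rob83]{Ro} A. J. Roberts, \emph{Highly nonlinear short-crested water waves}, J. Fluid Mech. 135 (1983).

\bibitem[SW81]{SW} L. W. Schwartz and A. K. Whitney, \emph{A semi-analytic solution for nonlinear standing waves in deep water}, J. Fluid Mech. 107 (1981).

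\bibitem[Sie42]{Si} C. L. Siegel, \emph{Iteration of analytic functions}, Ann. of Math. 43 (1942).

\bibitem[Str26]{St} D. J. Struik, \emph{D\'etermination rigoureuse des ondes irrotationnelles p\'eriodiques dans un canal \`a profondeur finie}, Math. Ann. 95 (1926).

\bibitem[TK60]{TK} I. Tadjbakhsh and J. B. Keller, \emph{Standing surface waves of finite amplitude}, J. Fluid Mech. 8 (1960).

\bibitem[Tan91]{Ta} S. Tanveer, \emph{Singularities in water waves and Rayleigh--Taylor instability}, Proc. Roy. Soc. London A 435 (1991).

\end{thebibliography}

\end{document}
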